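# Non-uniqueness of vanishing viscosity limits for the p-system and for genuinely nonlinear 2×2 systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** DiPerna proved in 1983 that bounded viscous approximations of a genuinely nonlinear 2×2 system of conservation laws converge along subsequences. We show that the limit can depend on the subsequence. We give three examples: a p-system with strictly convex pressure, a system of nonlinear elasticity, and a genuinely nonlinear system with polynomial flux. In each, one piecewise constant initial datum has uncountably many vanishing viscosity limits.

## 1. The problem and the result

Let $U_t+f(U)_x=0$ be a strictly hyperbolic system on the line with a strictly convex entropy. For a fixed bounded datum $\bar U$, consider

$$U^\nu_t+f(U^\nu)_x=\nu U^\nu_{xx},\qquad U^\nu(0,\cdot)=\bar U. \tag{1}$$

For genuinely nonlinear 2×2 systems, compensated compactness yields subsequences converging to entropy solutions [14, 20]. Whether the limit is unique is a long-standing question, recorded by Bianchini and Bressan [3] and again by Bressan, Marconi and Vaidya [7]. The related question of uniqueness of bounded entropy solutions is Open Problem 6 in [4].

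**Known positive results.** The limit is unique for scalar laws [18], for data of small total variation [3], and for certain triangular systems [6]. Genuinely nonlinear Temple systems generate a semigroup on $L^\infty$ data [5]. For genuinely nonlinear 2×2 systems, the uniqueness theorems of [7] and of Cheng, Faile and Krupa [9] cover Glimm–Lax solutions with small $L^\infty$ norm and some fractional regularity.

**Known negative results.** Sever [19] considered non-unique self-similar solutions of a system of five equations. Chen, Vasseur and Yu [8] constructed non-unique continuous weak solutions, without a convex entropy inequality. The strongest 2×2 result I know is Krupa's [17]. By computer-assisted convex integration, he obtains non-unique bounded solutions of a p-system satisfying one entropy inequality. His system is not genuinely nonlinear, and his solutions are not constructed as viscous limits. He also proves that the configurations he uses do not exist when $p''>0$.

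The p-system is
$$v_t-u_x=0,\qquad u_t+p(v)_x=0 .$$

**Theorem 1.** Each of the following classes contains a system and a datum $\bar U$ for which the solutions of (1) have uncountably many limit points in $L^1_{\rm loc}([0,\infty)\times\mathbb R)$ as $\nu\to0$.

* **(A) Convex pressure.** The p-system with $p\in C^\infty(\mathbb R)$, $-2\le p'\le-\frac12$, and $p''>0$ everywhere. Here the $U^\nu$ have uniformly bounded energy.
* **(B) Nonlinear elasticity.** The p-system with $p'<0$ and $(v-v_*)p''(v)<0$ for $v\ne v_*$. Here the $U^\nu$ are uniformly bounded.
* **(C) Polynomial flux.** A 2×2 polynomial system that is strictly hyperbolic, genuinely nonlinear in both fields, and has a uniformly convex entropy on a compact square. Here all $U^\nu$ take values in that square.

Every limit point is a weak solution with datum $\bar U$. It satisfies the entropy inequality for every convex $C^2$ entropy (with bounded Hessian in case (A), which includes the energy). Two of the limit points differ in every neighbourhood of $(0,0)$.

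The datum takes finitely many values and is constant outside a bounded interval. Its jumps accumulate only at $0$, and its variation on $\{|x|>r\}$ is $O(\log(1/r))$ as $r\to0$.

Part (C) answers the question above in the negative, and parts (B) and (C) give non-unique bounded entropy solutions. In (C) the solutions are continuous in time with values in $L^1_{\rm loc}$, by Talamini's theorem [21].

The fluxes are specially designed, so the theorem does not decide the γ-law case. It does not concern data that are small relative to a fixed flux. In (A), no $L^\infty$ bound is claimed.

**Method.** The starting point is the entropy formulation of Benyahia and Rosini [2] for a two-phase traffic model, which builds on [1]. They use a Kruzhkov-type family of entropies attached to one Riemann invariant. The other invariant is a marker that enters only as a parameter. In effect, the system is treated as a scalar law whose flux is selected by the marker.

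We use such a family for each invariant of a weakly nonlinear system, so that each wave family is the marker for the other. As in a phase-transition model, we prescribe different interactions on disjoint regions of state space.

The datum consists of square-wave packets $W_j$ and $Z_j$ of length $4^{-j}$, travelling in opposite directions. An intact $W_j$ clips the peaks of $Z_j$, and a clipped $Z_j$ clips $W_{j-1}$. A clipped $W_j$ leaves $Z_j$ intact, and an intact $Z_j$ leaves $W_{j-1}$ intact. The states of the $W_j$ therefore alternate. Since there is no smallest packet, both parities are possible.

Section 4 is a form of weakly nonlinear geometric optics [10, 16]. Parity across infinitely many scales has been used for other equations in [12, 13].

## 2. Weakly nonlinear systems

Let $U=(w,z)$ and
$$f(U)=(-w,z)+\delta F(U),$$
where $F=(F_1,F_2)$ is smooth and all its derivatives of positive order are bounded. For bounded data, (1) has a unique solution that is bounded on bounded time intervals. It is smooth for $t>0$ and depends continuously on $\nu>0$ in $L^1_{\rm loc}$. An entropy pair, defined by $\nabla q=\nabla\eta\,Df$, satisfies
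$$\eta(U)_t+q(U)_x=\nu\,\eta(U)_{xx}-\nu D^2\eta(U_x,U_x). \tag{2}$$

Given $R>0$, we assume the following for all small $\delta$, with constants independent of $\delta$. Both conditions are verified in Section 7.

**(E1)** Solutions of (1) with data in $[0,R]^2$ take values in a fixed closed convex set $\mathcal U$. On $\mathcal U$ there is an entropy $\eta_*$ with $C^{-1}I\le D^2\eta_*\le CI$.

**(E2)** For every smooth $\Phi$ with compactly supported $\Phi''$, there are entropy pairs $(\eta_\delta,q_\delta)$ on $\mathcal U$ with
$$\eta_\delta\to\Phi(z)\ \text{ in }C^1_{\rm loc},\qquad |\partial_w\eta_\delta|\le C\delta,\qquad |\partial_z\eta_\delta|+|D^2\eta_\delta|\le C .$$
If $\Phi$ is convex, then $D^2\eta_\delta\ge-C\delta I$. If $\Phi$ has compact support, then $|\eta_\delta|+|q_\delta|\le C$. The same holds with $w$ and $z$ exchanged.

Normalize $\eta_*$ and its flux so that $\eta_*\asymp|U|^2$ and $|q_*|\le C|U|^2$. Integrate (2) against $e^{-\sqrt{1+x^2}}$ and apply Gronwall's lemma. Uniformly for small $\delta$, for $\nu\le1$, and for data in $[0,R]^2$,
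$$U^\nu\ \text{ and }\ \sqrt\nu\,U^\nu_x\ \text{ are bounded in }L^2_{\rm loc}([0,\infty)\times\mathbb R). \tag{3}$$

**Theorem 2.** There exist $R,\varepsilon>0$ and $0\le\kappa\in C_c^\infty(\mathbb R)$ with the following property. Suppose $F$ satisfies (E1), (E2) and
$$\kappa(w-z)<\partial_w^2F_1,\ \partial_z^2F_2<\kappa(w-z)+\varepsilon\qquad\text{on }[0,R]^2. \tag{K}$$
Then for every sufficiently small $\delta$ there are a compactly supported datum in $[0,R]^2$, of the type described in Theorem 1, and a sequence $\nu_k\to0$ such that, for every $j\ge0$,
$$\limsup_{k+j\ \rm even}O_j(U^{\nu_k})\le\tfrac14,\qquad \liminf_{k+j\ \rm odd}O_j(U^{\nu_k})\ge\tfrac12 . \tag{4}$$
Here $O_j(U)$ is the mean of a bounded Lipschitz function of $U$ over a box $\mathcal R_j$, and the boxes shrink to the origin.

We assume (E1), (E2) and (K) until the end of Section 6. Put $\gamma=\delta\operatorname{Lip}F$, and take $\delta$ small enough that $\gamma\le1/100$.

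**Lemma 3.** Consider solutions of (1) with data in $[0,R]^2$.

1. For fixed $\nu$, if the difference of two data tends to zero in $L^2$, then the difference of the solutions tends to zero in $L^2_{\rm loc}$.
2. If two data agree on $[x_0-r,x_0+r]$, then, as $\nu\to0$, the difference of the solutions tends to zero in $L^2$ of the triangle $|x-x_0|+(1+4\gamma)t<r$.

*Proof.* Let $d$ be the difference of the solutions and put
$$\psi=\exp\big(-\gamma(|x-x_0|+(1+4\gamma)t)/\nu\big).$$
Since $|\psi_x|=\gamma\psi/\nu$, integration by parts gives
$$\frac{d}{dt}\int\psi|d|^2\le\int\psi\Big[-\frac{2\gamma^2}{\nu}|d|^2+4\gamma|d||d_x|-2\nu|d_x|^2\Big]\le0 .$$
This proves part 1. In part 2, the initial integral is at most $4R^2(\nu/\gamma)e^{-\gamma r/\nu}$, while $\psi\ge e^{-\gamma r/\nu}$ on the triangle. ∎

## 3. A periodic scalar problem

Write $\mathbb T=\mathbb R/\mathbb Z$ and $\langle\mu,g\rangle=\int g\,d\mu$. For $0<m<16$, let $S_m$ be the 1-periodic function equal to $16$ on $(0,m/16)$ and to $0$ on $(m/16,1)$. Its mean is $m$.

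Let $H(t,s)$ be measurable in $t\geq 0$ and smooth in $s\in[0,16]$. Assume that its $s$-derivatives are bounded and that $\inf H_{ss}>0$. Define the *accumulated convexity*
$$K_t(s)=\int_0^tH_{ss}(t',s)\,dt' .$$

**Lemma 4.** Let $\sigma_{t,\theta}$, for $t>0$ and $\theta\in\mathbb T$, be a measurable family of probability measures on $[0,16]$. Suppose that
$$\iint\Big[\langle\sigma,\Phi\rangle\varphi_t+\langle\sigma,G_\Phi(t,\cdot)\rangle\varphi_\theta\Big]d\theta\,dt+\int\Phi(S_m)\varphi(0,\cdot)\,d\theta\ge0 \tag{5}$$
for all smooth convex $\Phi$ and all test functions $\varphi\ge0$, where $G_\Phi(t,s)=\int_0^s\Phi'H_s$. Then, after modification on a null set of times, $\mu_t=\int\sigma_{t,\theta}\,d\theta$ has the following properties.

* **(P1)** Its mean is $m$, and $\langle\mu_t,g\rangle$ is nonincreasing in $t$ for continuous convex $g$.
* **(P2)** If $g\ge0$ is continuous and $g(0)=g(16)=0$, then $\langle\mu_t,g\rangle\le\int_0^{16}gK_t$.
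* **(P3)** If $m<a<16$ and $\int_m^aK_t>1$, then $\mu_t$ is supported in $[0,a]$.
* **(P4)** If $g$ is 1-Lipschitz, then $|\langle\mu_t-\mu_{t'},g\rangle|\le32\int_0^{16}|K_t-K_{t'}|$.

*Proof. An explicit solution.* For $t>0$, the function $\Lambda_t(s)=\int_0^tH_s(t',s)\,dt'$ is increasing, with derivative $K_t$. Let $Y(t,\cdot)$ be its inverse, extended by $0$ on the left and by $16$ on the right. Then $Y$ is locally Lipschitz for $t>0$. Differentiating $\Lambda_t(Y)=\theta$ shows that $Y_t+H(t,Y)_\theta=0$.

Since $0<m<16$, there is a unique $\theta_*(t)$ with
$$\int_{\theta_*}^{\theta_*+1}Y(t,\theta)\,d\theta=m .$$
The values $s_-=Y(t,\theta_*)$ and $s_+=Y(t,\theta_*+1)$ satisfy $s_-<m<s_+$. Hence $\theta_*$ is locally Lipschitz, and differentiation gives
$$(s_+-s_-)\dot\theta_*=H(t,s_+)-H(t,s_-).$$

Let $V(t,\cdot)$ be the periodic extension of $Y(t,\cdot)$ from $(\theta_*,\theta_*+1)$. Its only jump is downward and satisfies the Rankine–Hugoniot condition. As $H$ is convex in $s$, $V$ is an entropy solution. Also $V(t,\cdot)\to S_m$ in $L^1$ as $t\to0$.

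*Identification of $\sigma$.* We use DiPerna's doubling argument [15]. For $t<0$ set $H=0$, $V=S_m$ and $\sigma=\delta_{S_m}$. By approximation, (5) holds for the entropies $|s-k|$.

Add these inequalities for $\sigma_{t,\theta}$ and $V(t',\theta')$, with test function $\chi(t)\Theta_a(t-t')\Theta_{a'}(\theta-\theta')$. Here $\chi\ge0$, and $\Theta_a$ is a mollifier of width $a$. The flux terms cancel up to an error bounded by
$$\frac C{a'}\iint\chi(t)\Theta_a(t-t')\,\|H_s(t,\cdot)-H_s(t',\cdot)\|_{L^1(0,16)}\,dt\,dt' .$$
This tends to zero as $a\to0$. Letting $a'\to0$ afterwards shows that $\int\langle\sigma_{t,\theta},|\cdot-V(t,\theta)|\rangle\,d\theta$ is nonincreasing. It vanishes for $t<0$, so $\sigma=\delta_V$.

*The properties.* Thus $\mu_t$ is the distribution of the values of $V(t,\cdot)$, and (P1) follows. The measure $\mu_t$ is supported in $[s_-,s_+]$, and its restriction to $(0,16)$ is $K_t\mathbf 1_{(s_-,s_+)}\,ds$. This gives (P2). It also gives (P3), because $s_+>a$ would imply $\mu_t((m,a))>1$.

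Finally, $V(t,\theta+\Lambda_t(0))$ has variation at most $32$ per period. It solves a conservation law whose flux has Lipschitz constant $\int_0^{16}H_{ss}(t,s)\,ds$. Its $L^1(\mathbb T)$ increment between $t$ and $t'$ is therefore at most $32\int|K_t-K_{t'}|$. This is (P4). ∎

## 4. Each family is a marker for the other

Let $\delta_n\to0$ and $0<\nu_n\le\delta_n^3$. Let $U^n$ solve (1) with these parameters and with data $(\bar w^n,\bar z^n)$ in $[0,R]^2$. By (3), after passing to a subsequence, $w^n$ and $z^n$ generate Young measures $\mu^w_{t,x}$ and $\mu^z_{t,x}$.

**Proposition 5.** Let $J$ be an open interval.

1. Suppose that, for all large $n$, $\bar z^n$ takes values in a compact interval $I$ on $J$. Then $\mu^z_{t,y+t}$ is supported in $I$ for a.e. $t>0$ and $y\in J$.
2. Suppose that, for all large $n$, $\bar z^n(x)=c+S_m(2bx/\delta_n)$ on $J$, where $b>0$. Then, for a.e. $y\in J$, the laws $\mu_t$ of $z-c$ under $\mu^z_{t,y+t}$ satisfy (P1)–(P4) with
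$$K_t(s)=2b\int_0^t\big\langle\mu^w_{t',y+t'},\,\partial_z^2F_2(\cdot,c+s)\big\rangle\,dt' . \tag{6}$$

The symmetric statements hold for $w$, along the lines $x=y-t$ and with $\partial_w^2F_1$.

*Proof.* We omit the index $n$. Take the pair from (E2), normalized by $q_\delta(0)=\eta_\delta(0)$, and put $Q_\delta=(q_\delta-\eta_\delta)/\delta$. Its gradient
$$\nabla Q_\delta=(-2\delta^{-1}\partial_w\eta_\delta,\,0)+\nabla\eta_\delta\,DF$$
is uniformly bounded. Along a subsequence, $Q_\delta$ converges locally uniformly to a function $Q$ with
$$\partial_zQ=\Phi'(z)\,\partial_zF_2 . \tag{7}$$
The functions $\eta_\delta$ and $Q_\delta$ grow at most linearly, uniformly in $\delta$. By (3), they can be replaced by their limits when computing weak limits.

In the variables $t$ and $y=x-t$, for convex $\Phi$, equation (2) gives
$$\partial_t\eta_\delta+\delta\,\partial_yQ_\delta\le\nu\,\partial_y^2\eta_\delta+C\delta\,\nu|U_y|^2 . \tag{8}$$

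*Part 1.* Choose a convex $\Phi\ge0$ that vanishes exactly on $I$. The limit of (8) is $\partial_t\langle\mu^z,\Phi\rangle\le0$, with zero initial value on $J$. This proves part 1. In particular, $\mu^w$ and $\mu^z$ are supported in $[0,R]$.

*Independence.* Put $\theta^n=2by/\delta \bmod 1$. Pass to a subsequence along which $(w^n,z^n,\theta^n)$ generates a Young measure. We claim that under this measure $w$ is independent of $(z,\theta)$.

Take $\Phi,\Psi\in C_c^\infty(\mathbb R)$ and $\chi\in C^\infty(\mathbb T)$. By (E2) there are uniformly bounded entropy pairs with
$$(\eta,q)\to(\Phi(z),\Phi(z)),\qquad(\tilde\eta,\tilde q)\to(\Psi(w),-\Psi(w))$$
locally uniformly. With $\chi=\chi(\theta^n)$, equation (2) gives
$$(\chi\eta)_t+(\chi q)_x=(\nu\chi\eta_x)_x+2b\chi'Q_\delta-\frac{2b\nu}{\delta}\chi'\eta_x-\nu\chi D^2\eta(U_x,U_x).$$
By (3) and $\nu\le\delta^3$, the first term on the right tends to zero in $H^{-1}_{\rm loc}$, and the others are bounded in $L^1_{\rm loc}$. The left side is bounded in $W^{-1,\infty}$. By Murat's lemma it is precompact in $H^{-1}_{\rm loc}$, and so is $\tilde\eta_t+\tilde q_x$.

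The div–curl lemma [22] now applies to $\chi(\eta\tilde q-q\tilde\eta)$. With bars denoting weak limits, it yields
$$\overline{\Psi(w)\Phi(z)\chi(\theta)}=\overline{\Psi(w)}\;\,\overline{\Phi(z)\chi(\theta)} .$$
This proves the claim. The $\theta$-marginal is Lebesgue measure, so the joint Young measure has the form $\mu^w(dw)\,\sigma_{t,y,\theta}(dz)\,d\theta$.

*Part 2.* Test (8) with $\psi(y)\varphi(t,\theta^n)$, where $\psi,\varphi\ge0$ and $\psi\in C_c^\infty(J)$. The right side and the term containing $\psi'$ contribute $O(\nu/\delta^2+\delta)$. In the limit,
$$\int\psi(y)\Big\{\iint\big[\langle\sigma,\Phi\rangle\varphi_t+2b\langle\mu^w\otimes\sigma,Q\rangle\varphi_\theta\big]d\theta\,dt+\int\Phi(c+S_m)\varphi(0,\cdot)\,d\theta\Big\}dy\ge0 .$$

We may subtract $Q(w,c)$ from $Q$, because its average does not depend on $\theta$. Now use (7) and countable dense families of $\Phi$ and $\varphi$. For a.e. $y\in J$, the translate of $\sigma$ by $-c$ satisfies (5) with
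$$H(t,s)=2b\,\langle\mu^w_{t,y+t},F_2(\cdot,c+s)\rangle .$$
By part 1 this translate is supported in $[0,16]$, and by (K) we have $\inf H_{ss}>0$. Lemma 4 applies. ∎

## 5. The cascade

### Constants and interactions

We use two kinds of $z$-packet, indexed by $i=1,2$. Starting from $\tau_1=\frac12$, define successively
$$\alpha_i=\frac{\tau_i}{1024},\qquad b_i=\frac{256}{\alpha_i\tau_i},\qquad \Gamma_i=10^5\,b_i\,e^{1600b_i},\qquad \ell_i=\frac1{8\Gamma_i},\qquad\text{with }\ \tau_2=\frac{\ell_1}2 .$$
Then $\Gamma_1<\Gamma_2$ and $\ell_2<\ell_1<\frac14$. Put $\varepsilon=\tau_2/(200\Gamma_2)$, and fix an **odd** integer $M\ge3$ with $4^{-M}\le\varepsilon$.

For $j\in\mathbb Z$, let $[j]\in\{0,\dots,M-1\}$ be its residue modulo $M$. Set
$$c_j=40(1+[j]),\qquad d_{j,i}=40(M+1)(2[j]+i),\qquad R=80M(M+1)+16 .$$
Fix a smooth $\rho\ge0$ with integral $1$ and support in $(-\varepsilon,\varepsilon)$. Define
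$$\kappa(v)=\sum_{j=0}^{M-1}\sum_{i=1}^2\Big[\alpha_i\,\rho(v-c_j+d_{j,i}-10)+40\,\rho(v-c_{j-1}+d_{j,i})\Big].$$

Let $c$ be $0$ or one of the $c_j$, and let $d$ be $0$ or one of the $d_{j,i}$. Distinct pairs $(c,d)$ have distinct differences $c-d$, all multiples of $40$. Hence, for $s,r\in[0,16]$,
$$\kappa\big((c+s)-(d+r)\big)=\begin{cases}\alpha_i\,\rho(s-r-10)&\text{if }(c,d)=(c_j,d_{j,i}),\\ 40\,\rho(s-r)&\text{if }(c,d)=(c_{j-1},d_{j,i}),\\ 0&\text{otherwise.}\end{cases} \tag{9}$$

### Data and observables

Let $J_j=(4^{-j},2\cdot4^{-j})$. For $\omega\in\{1,2\}^{\mathbb Z}$, define $\bar U_\omega=(\bar w,\bar z)$ by
$$\begin{aligned}\bar w(x)&=c_j+S_1(2\cdot4^jx/\delta)&&\text{for }x\in J_j&&(\text{packet }W_j),\\ \bar z(x)&=d_{j,\omega_j}+S_3(2b_{\omega_j}4^jx/\delta)&&\text{for }-x\in J_j&&(\text{packet }Z_j).\end{aligned}$$
Each component is zero elsewhere. Let $U_\omega^\nu$ be the corresponding solution of (1).

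We use the coordinates $\xi=t+x$ and $\zeta=t-x$. Put $h(s)=2\min\{(s-8)^+,8\}$. Let $O_j(U)$ be the mean of $h(w-c_j)$ over
$$\mathcal R_j=\{1<4^j\xi<2,\ \ \tfrac12<4^j\zeta<\tfrac34\}.$$
This measures the peaks of $W_j$ after it has crossed $Z_{j+1}$ and before it meets $Z_j$. The mean of $h(S_1)$ is $1$.

**Proposition 6.** There is $\delta_0>0$ such that the following holds for all $\delta\le\delta_0$, all $\omega$, all $j\in\mathbb Z$, and all $0<\nu\le4^{-j}\delta^3$. With $i=\omega_j$ and $O_l=O_l(U_\omega^\nu)$,
$$O_j\le\ell_i\ \Longrightarrow\ O_{j-1}\ge\tfrac12,\qquad\qquad O_j\ge\tau_i\ \Longrightarrow\ O_{j-1}\le\ell_2 .$$

*Proof.* Suppose one of the implications fails along a sequence $\delta_n\to0$. Replace $U(t,x)$ by $U(4^{-j}t,4^{-j}x)$. This reduces to $j=0$ and $\nu_n\le\delta_n^3$. It shifts $\omega$ and relabels the offsets cyclically, which preserves (9).

Pass to a subsequence along which the relabelling is fixed, every $\omega_l$ is eventually constant, and the Young measures of Section 4 exist. Write $O_0$ and $O_{-1}$ for the limits of the observables, and drop the index $i=\omega_0$. It suffices to prove
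$$O_0\le\ell\ \Longrightarrow\ O_{-1}\ge\tfrac34,\qquad\qquad O_0\ge\tau\ \Longrightarrow\ O_{-1}=0. \tag{10}$$

By Proposition 5, $\mu^w$ is supported in $c_l+[0,16]$ for $\xi\in J_l$, and it is the Dirac mass at $0$ outside these strips. The analogous statement holds for $\mu^z$ and the strips $\zeta\in J_l$. After subtracting the offsets, denote the three relevant laws as follows.

| Law | Packet | Strip | Mean |
|---|---|---|---|
| $A_{\xi,\zeta}$ | $W_0$ | $1<\xi<2$ | $1$ |
| $B_{\xi,\zeta}$ | $Z_0$ | $1<\zeta<2$ | $3$ |
| $A^*_{\xi,\zeta}$ | $W_{-1}$ | $4<\xi<8$ | $1$ |

All pointwise statements below hold almost everywhere.

In (6) we have $2\,dt=d\xi$, and in its counterpart for $w$ we have $2\,dt=d\zeta$. Let $4<\xi<8$. By (K) and (9), the accumulated convexity of $B$, for $1<\zeta<2$, is
$$K^B(r)=b\alpha\int_1^2\langle A_{\xi',\zeta},\rho(\cdot-r-10)\rangle\,d\xi'+40b\int_4^\xi\langle A^*_{\xi',\zeta},\rho(\cdot-r)\rangle\,d\xi'+E^B(r). \tag{11}$$
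That of $A^*$, for $1<\zeta<3$, is
$$K^*(s)=10\int_1^{\min(\zeta,2)}\langle B_{\xi,\zeta'},\rho(s-\cdot)\rangle\,d\zeta'+E^*(s). \tag{12}$$

The remainders $E^B$ and $E^*$ are nonnegative, and each has integral at most $500b\varepsilon$ over $[0,16]$. Indeed, they have two sources.

* The excess over $\kappa$ in (K) acts over a length at most $11$. It contributes at most $176b\varepsilon$.
* Any other packet that is crossed and has a nonzero entry in (9) has index at least $M-1$. Such packets occupy a length at most $2\cdot4^{1-M}\le8\varepsilon$. They contribute at most $320b\varepsilon$.

*Step 1: a Gronwall estimate.* Let $g\ge0$ be 1-Lipschitz on $\mathbb R$ and zero outside $(0,16)$, so that $g\le8$. Put
$$X_g=\int_1^2\!\!\int_1^2\langle A_{\xi,\zeta},g(\cdot-10)\rangle\,d\xi\,d\zeta,\qquad P(\xi)=\operatorname*{ess\,sup}_{1<\zeta<3}\langle A^*_{\xi,\zeta},g\rangle .$$
Averaging $g$ against $\rho$ changes it by at most $\varepsilon$. Thus (P2), (11) and (12) give
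$$\langle B_{\xi,\zeta},g\rangle\le4200b\varepsilon+b\int_1^2\langle A_{\xi',\zeta},g(\cdot-10)\rangle\,d\xi'+40b\int_4^\xi P$$
and
$$P(\xi)\le4010b\varepsilon+10\int_1^2\langle B_{\xi,\zeta},g\rangle\,d\zeta\le10^5b\,(\varepsilon+X_g)+400b\int_4^\xi P .$$
By Gronwall's lemma,
$$\langle A^*,g\rangle\le\Gamma(\varepsilon+X_g)\qquad\text{on }\mathcal R_{-1}. \tag{13}$$

*Step 2: the first implication.* Take $g(s)=(\min\{s,16-s\})^+$. On $[0,16]$, the function $h$ is convex, $h(s)=s-g(s)$, and $g(s-10)\le h(s)$. By (P1), $X_g\le O_0$. Since $A^*$ has mean $1$, (13) gives
$$O_{-1}\ge1-\Gamma(\varepsilon+O_0).$$
This is at least $\frac34$ when $O_0\le\ell$.

*Step 3: intermediate heights are rare.* Take $g(s)=\operatorname{dist}(s,\mathbb R\setminus(7,16))$. Then $X_g=0$ and $g\ge1$ on $[8,15]$. Hence $A^*([8,15])\le\Gamma_2\varepsilon$ on $\mathcal R_{-1}$.

This estimate used no assumption on $O_0$. After rescaling, the same argument applies to the packets $W_1,Z_1,W_0$ and gives
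$$A([8,15])\le\Gamma_2\varepsilon\qquad\text{on }\mathcal R_0. \tag{14}$$

*Step 4: the second implication.* Assume $O_0\ge\tau$, and put $h_1(s)=(s-14)^+$. On $[0,16]$ we have $h\le16\cdot\mathbf 1_{[8,15]}+16h_1$. By (14), the mean of $\langle A,h_1\rangle$ over $\mathcal R_0$ is at least $\tau/16-\Gamma_2\varepsilon$.

For $\frac12<\zeta<2$, the only packet that $W_0$ meets is $Z_0$. Over this range its accumulated convexity increases by at most $\alpha+24\varepsilon$ in $L^1(0,16)$. By (P4), for $1<\zeta<2$,
$$\int_1^2\langle A_{\xi,\zeta},h_1\rangle\,d\xi\ge\frac\tau{16}-\Gamma_2\varepsilon-32(\alpha+24\varepsilon)\ge\frac\tau{64}.$$
Since $h_1\le2\cdot\mathbf 1_{[14,16]}$ on $[0,16]$, we obtain $\int_1^2A_{\xi,\zeta}([14,16])\,d\xi\ge\tau/128$. The first term of (11) then gives
$$\int_3^7K^B\ge\frac{b\alpha\tau}{128}=2 .$$

By (P3), $B$ is supported in $[0,7]$ for $4<\xi<8$. Its mean is $3$, so $B([2,7])\ge\frac15$. Now (12) gives $\int_1^8K^*\ge2$ for $2<\zeta<3$. By (P3) again, $A^*$ is supported in $[0,8]$ on $\mathcal R_{-1}$. Thus $O_{-1}=0$, which proves (10). ∎

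## 6. Proof of Theorem 2

Fix $\delta\le\delta_0$. Call a value *high* if it is at least $\frac12$, and *low* if it is at most $\ell_2$. For either kind of packet, Proposition 6 turns high into low and low into high. Hence:

$(*)$ If $\nu\le4^{-j}\delta^3$ and $O_j(U_\omega^\nu)$ is high or low, then $O_j,O_{j-1},O_{j-2},\dots$ alternate between high and low.

The triangle of Lemma 3 with base $4^{-j}[-1,3]$ contains $\mathcal R_j$. Hence:

$(**)$ If two data in $[0,R]^2$ agree on $4^{-j}[-1,3]$, then the difference of the corresponding values of $O_j$ tends to zero as $\nu\to0$.

Let $\mathbf 1$ denote the constant sequence $\omega\equiv1$. There are two cases.

**Case 1: $O_{j_0}(U_{\mathbf 1}^\nu)\le\ell_1$ for some $j_0$ and some $\nu\le4^{-j_0}\delta^3$.**

By Proposition 6, $O_{j_0-1}(U_{\mathbf 1}^\nu)$ is high, so $(*)$ applies. The datum satisfies $\bar U_{\mathbf 1}(4^Mx)=\bar U_{\mathbf 1}(x)$. With $\nu_k=4^{-kM}\nu$, scaling gives
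$$O_j(U_{\mathbf 1}^{\nu_k})=O_{j-kM}(U_{\mathbf 1}^{\nu}).$$
Since $M$ is odd, for large $k$ this value is high or low according to the parity of $j+k$. We take $\omega=\mathbf 1$.

**Case 2: $O_j(U_{\mathbf 1}^\nu)>\ell_1$ whenever $\nu\le4^{-j}\delta^3$.**

We choose inductively integers $n_1<n_2<\cdots$ of alternating parity and viscosities $\nu_k$, starting from $n_1=1$. Given $n_1,\dots,n_k$, let $\omega^k$ equal $2$ at these indices and $1$ elsewhere.

The data $\bar U_{\omega^k}$ and $\bar U_{\mathbf 1}$ agree on $4^{-n_k}[-1,3]$. By $(**)$ and $\tau_2<\ell_1$, there is $\nu_k\le4^{-n_k}\delta^3$ with
$$O_{n_k}(U_{\omega^k}^{\nu_k})>\tau_2 .$$
Choose $n_{k+1}$, of the opposite parity to $n_k$, so large that this inequality persists for every $\omega$ that agrees with $\omega^k$ at all indices below $n_{k+1}$. This is possible by part 1 of Lemma 3, because the data then differ only where $|x|<2\cdot4^{-n_{k+1}}$.

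Let $\omega$ equal $2$ exactly at the indices $n_k$. Then $O_{n_k}(U_\omega^{\nu_k})>\tau_2$ and $\omega_{n_k}=2$. By Proposition 6, $O_{n_k-1}(U_\omega^{\nu_k})$ is low. By $(*)$, for $j<n_k$ the value $O_j(U_\omega^{\nu_k})$ is high or low according to the parity of $j+k$.

**Conclusion.** In both cases (4) holds for $\bar U_\omega$, after shifting $k$ by one if necessary. By $(**)$, it also holds for
$$\bar U=\bar U_\omega\mathbf 1_{[-1,3]} .$$
This datum has compact support and takes finitely many values. The number of jumps in a packet is bounded independently of its index, which gives the logarithmic bound on the variation. ∎

## 7. Proof of Theorem 1

### The p-system

Choose $\pi$ with $\pi''$ in the Schwartz class and
$$\kappa<\pi''<\kappa+\varepsilon\qquad\text{on }[-R,R]. \tag{15}$$
For (A), take $\pi''>0$ everywhere. For (B), let $\pi''$ have exactly one zero, a simple one at $v_*=R+1$. Set
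$$p(v)=-v+2\delta\pi(v),\qquad w=\frac{u+v}2,\qquad z=\frac{u-v}2 .$$
The p-system then has the form of Section 2, with $F_1=F_2=\pi(w-z)$. Condition (K) is (15). Condition (E1) holds with $\mathcal U=\mathbb R^2$ and the mechanical energy.

To check (E2), put $\lambda=\sqrt{-p'}$ and $L(v)=\int_0^v\lambda$. Then
$$\lambda=1+O(\delta),\qquad\int(1+v^4)|\lambda'|\,dv=O(\delta). \tag{16}$$
The entropy equations are $q_u=-\eta_v$ and $q_v=-\lambda^2\eta_u$. Writing
$$\eta=\frac{r_++r_-}{\sqrt\lambda},\qquad q=\sqrt\lambda\,(r_--r_+),$$
they become
$$\partial_vr_\pm=\pm\lambda\,\partial_ur_\pm+\frac{\lambda'}{2\lambda}\,r_\mp . \tag{17}$$
The derivatives $\partial_u^kr_\pm$ satisfy the same system.

Solve (17) with $r_+=0$ and $r_-=\Phi(u/2)$ at $v=0$, and put $Z=(u-L(v))/2$. Integrate along characteristics and use (16) and Gronwall's lemma. Whenever $\Phi^{(k)}$ is bounded, this gives
$$|\partial_u^kr_+|+|\partial_u^k(r_--\Phi(Z))|\le C\delta\qquad\text{on }\mathbb R^2 .$$
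Taking $k=1,2$, we obtain, uniformly on $\mathbb R^2$,
$$d\eta=\Phi'(Z)\,dz+O(\delta),\qquad D^2\eta=\Phi''(Z)\,dz^2+O(\delta).$$
For compactly supported $\Phi$, the case $k=0$ bounds $\eta$ and $q$. Also $Z\to z$ locally uniformly. This proves (E2) for $z$. Exchanging $r_+$ and $r_-$ proves it for $w$. Theorem 2 therefore applies.

*Bounds in (B).* The sets $\{|u|+|L(v)-L(v_*)|\le C\}$ are compact and convex, and they are bounded by level curves of the Riemann invariants. They are invariant for (1) by [11]. Thus the $U^\nu$ are uniformly bounded.

*Bounds in (A).* The energy estimate bounds $U^\nu$ in $L^\infty_tL^2_x$. We also need higher integrability. Solve (17) with $r_\pm=G(u):=1+u^2+u^4$ at $v=0$. For $k=0,2$,
$$G^{(k)}(a+a')\le C(1+|a'|^4)\,G^{(k)}(a).$$
Using (16), the same integration along characteristics gives
$$\partial_u^kr_\pm=(1+O(\delta))\,G^{(k)}(u\pm L(v)),\qquad k=0,2 .$$
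Hence $\eta\asymp1+|U|^4$ and $|q|\le\lambda\eta$. This entropy is convex, since $|\eta_{uv}|\le\lambda\eta_{uu}$ and $\eta_{vv}=\lambda^2\eta_{uu}$. The weighted estimate used for (3) now bounds $U^\nu$ in $L^4_{\rm loc}$.

### The polynomial system

By Weierstrass's theorem, choose a polynomial $\pi$ satisfying (15). Put
$$\begin{aligned}F_1&=\pi(w-z)-\Big(1-\frac wR\Big)\pi(-z)-\frac wR\,\pi(R-z),\\ F_2&=\pi(w-z)-\Big(1-\frac zR\Big)\pi(w)-\frac zR\,\pi(w-R).\end{aligned}$$
Then (K) holds. To fit Section 2, multiply $F$ by a cutoff equal to $1$ near $\mathcal U=[0,R]^2$.

We have $F_1=0$ for $w\in\{0,R\}$ and $F_2=0$ for $z\in\{0,R\}$. So each of $w$, $R-w$, $z$, $R-z$ solves a linear equation $y_t+(ay)_x=\nu y_{xx}$ with bounded $a$, and stays nonnegative. Thus $\mathcal U$ is invariant and the cutoff has no effect.

The eigenvalues are $-1+\delta\,\partial_wF_1$ and $1+\delta\,\partial_zF_2$, up to $O(\delta^2)$ in $C^1$. The eigenvectors are within $O(\delta)$ of the coordinate vectors. By (K), for small $\delta$ the system is strictly hyperbolic and genuinely nonlinear on a fixed neighbourhood of $\mathcal U$. It has Riemann coordinates there that are close to $(w,z)$.

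Entropies are the solutions of
$$\big(2+\delta(\partial_zF_2-\partial_wF_1)\big)\eta_{wz}+\delta\,\partial_zF_1\,\eta_{ww}-\delta\,\partial_wF_2\,\eta_{zz}=0 .$$
Uniformly for small $\delta$, this linear equation is strictly hyperbolic with respect to the line $w+z=0$. Solve it with the Cauchy data of $\Phi(z)$ on that line. The difference $\eta_\delta-\Phi(z)$ has zero data and a source that is $O(\delta)$ in every $C^k$ norm. Standard energy estimates give
$$\eta_\delta=\Phi(z)+O(\delta)\quad\text{in }C^2\text{ on compact sets.}$$
The same holds with $w$ in place of $z$, so (E2) follows. Adding entropies close to $w^2$ and $z^2$ gives (E1). Theorem 2 applies.

### The limit points

We use the following compactness theorems. Suppose that $\eta(U^k)_t+q(U^k)_x$ is precompact in $H^{-1}_{\rm loc}$ for every entropy pair with $\eta,q,\nabla\eta,D^2\eta$ bounded on the state domain. Then a subsequence of $U^k$ converges almost everywhere in each of these situations.

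* **DiPerna [14].** The $U^k$ take values in a compact rectangle in Riemann coordinates on which the 2×2 system is strictly hyperbolic and genuinely nonlinear.
* **DiPerna [14].** The $U^k$ are uniformly bounded and the system is as in (B).
* **Shearer [20].** The $U^k$ are bounded in $L^\infty_tL^2_x$, and the system is the p-system with $-p'$ between two positive constants, $p''\ne0$, and $p'',p'''\in L^2\cap L^\infty$.

For viscous solutions, the $H^{-1}$ condition follows from (2), (3) and Murat's lemma. In all three cases the $U^\nu$ are bounded in $L^4_{\rm loc}$. Hence every sequence $\nu\to0$ has a subsequence along which $U^\nu$ converges in $L^2_{\rm loc}$. Passing to the limit in (1) and (2) gives the weak formulation and the stated entropy inequalities, with datum $\bar U$.

Take one limit along the even terms of the sequence $\nu_k$ in Theorem 2, and one along the odd terms. By (4), these limits have different values of $O_j$ for every $j\ge0$. They therefore differ in every neighbourhood of the origin.

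Finally, $\nu\mapsto O_0(U^\nu)$ is continuous. By (4), it takes each value $a\in(\frac14,\frac12)$ along some sequence $\nu\to0$. A limit point $U_a$ of that sequence satisfies $O_0(U_a)=a$. The solutions $U_a$ are distinct, which proves Theorem 1. ∎
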